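\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}

\title{\textbf{Orthogonal Duality and\\ Universality of Dynamical Percolation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Critical site percolation on the triangular lattice, with sites resampled independently, is known to converge to continuum dynamical percolation. We prove that the same limit appears, up to a linear change of time, when the sites evolve by an exclusion process with any non-zero, summable, translation invariant kernel. For symmetric kernels this was predicted by Garban and Vanneuville. More generally, we identify the scaling limit of every translation invariant finite range dynamics that preserves the critical measure, reversible or not. The limit is continuum dynamical percolation, unless no move can alter a connection, in which case it is constant. The proof combines duality through Krawtchouk polynomials with a law of large numbers for pivotal moves.
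\end{abstract}

\section{Motivations and main results}

\subsection{Introduction}

Franceschini and Giardin\`a \cite{FG} showed that a series of conservative Markov processes have duality functions which are orthogonal polynomials for the stationary measure. Their method is to rewrite the generator, through recurrence relations and ladder operators, as an operator on the degrees of the polynomials. Orthogonality then turns information about the dual particles into $L^2$ estimates for the original process. In this paper we apply that idea to a problem in planar percolation.

In dynamical percolation \cite{HPS} each site is resampled at the rings of its own Poisson clock. At the critical point of the triangular lattice, crossing events are noise sensitive \cite{BKS}, and infinite clusters appear at exceptional times \cite{SSt}. A crossing of size $n$ decorrelates on the time scale $n^{-3/4+o(1)}$ \cite{GPS10}; see \cite{TV} for a second proof. Garban, Pete and Schramm \cite{GPS13,GPS18} proved that on this scale the whole evolution converges to a Markov process, called \emph{continuum dynamical percolation}. Their construction relies on the independence of the updates.

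The exclusion process preserves the same measure, but it moves the open sites instead of resampling them. Broman, Garban and Steif \cite{BGS} proved that crossings are sensitive to exclusion dynamics whose range grows polynomially with $n$. Garban and Vanneuville \cite{GV} obtained exceptional times for the kernels $|z|^{-2-\alpha}$ with $\alpha<217/816$. Both arguments need long jumps. In \cite[Remark 1.8]{GV} it was predicted, and announced as work in progress, that every symmetric translation invariant kernel has the same scaling limit as the independent dynamics, after multiplying time by a constant. To our knowledge no proof has appeared for any kernel.

We prove this prediction. We also show that the symmetry, the conservation law and the particular form of the moves are all irrelevant to the limit.

\subsection{Results}

Let $\T$ be the triangular lattice, with one lattice direction horizontal. We identify its sites with hexagonal tiles. A tile $x$ is open in $\omega\in\{0,1\}^\T$ if $\omega_x=1$. Let $\mu$ be the Bernoulli$(1/2)$ product measure, and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mu)$. We write $B(x,r)$ for the ball in the graph distance, and $B_r=B(0,r)$. The \emph{outer ring} of this ball consists of the tiles at distance exactly $r$. A function is \emph{local} if it depends on finitely many tiles.

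\begin{definition}[Local dynamics]\label{def:dyn}
A \emph{rule} $q$ consists of a finite set $D\subset\T$ and rates $q(\sigma,\sigma')\ge0$ for $\sigma\ne\sigma'$ in $\{0,1\}^D$. A pair with positive rate is a \emph{move}. Put
\[
L^q_0f(\omega)=\sum_{\sigma}q(\omega_D,\sigma)\,[f(\omega^\sigma)-f(\omega)],
\qquad L^q=\sum_{x\in\T}L^q_x ,
\]
where $\omega^\sigma$ equals $\sigma$ on $D$ and $\omega$ elsewhere, and $L_x^q$ is the translate of $L_0^q$ by $x$. The rule is \emph{stationary} if $\E[L^qf]=0$ for all local $f$. A \emph{local dynamics} is the Feller process $(\omega(t))_{t\ge0}$, started from $\mu$, with generator $L=\sum_jL^{q_j}$, where the $q_j$ are stationary rules such that
\[
\sup_j|D_j|<\infty,\qquad \sum_j\max q_j<\infty .
\]
\end{definition}

The process exists, $\mu$ is invariant, and local functions form a core \cite[Chapter I]{Lig}. The diameters of the sets $D_j$ need not be bounded. In particular the definition includes the exclusion process
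\begin{equation}\label{eq:excl}
Lf(\omega)=\sum_{x}\sum_{z\ne0}K(z)\,\omega_x(1-\omega_{x+z})\,[f(\omega^{x,x+z})-f(\omega)]
\end{equation}
for any summable $K\ge0$, where $\omega^{x,y}$ is $\omega$ with the values at $x$ and $y$ exchanged. Independent resampling at rate one has generator $-N$, where
\[
Nf(\omega)=\tfrac12\sum_x[f(\omega)-f(\omega^x)]
\]
and $\omega^x$ is $\omega$ flipped at $x$.

\begin{definition}[Essential move]
A move is \emph{essential} if, for some $R$ with $D\subset B_{R-1}$ and some colouring of $B_R\setminus D$, it changes which tiles of the outer ring are joined by open paths in $B_R$.
\end{definition}

A \emph{quad} is a topological rectangle with two distinguished opposite sides. It is crossed if an open path inside it joins these sides. The set of crossed quads of the rescaled configuration $n^{-1}\omega$ is a point of the compact metrizable space $\cS$ of Schramm and Smirnov \cite{SSm}. Call a quad \emph{rectilinear} if its boundary consists of finitely many horizontal and vertical segments. Let $\cC$ be the algebra of functions on $\cS$ that depend on the crossings of finitely many rectilinear quads. For $G\in\cC$ put $G_n(\omega)=G(n^{-1}\omega)$. We reserve $F_n$ for the indicator of the left-right crossing of $[0,n]^2$.

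Let $\tau_n=n^{-3/4+o(1)}$ be the time scale of \cite{GPS18}, so that $1/\tau_n$ is $n^2$ times the four-arm probability up to distance $n$. Continuum dynamical percolation $(\omega^\infty(t))_{t\ge0}$ is the limit of $(n^{-1}\omega(t\tau_n))_{t\ge0}$ for the generator $-N$.

\begin{theorem}\label{thm:main}
Let $L$ generate a local dynamics.
\begin{enumerate}
\item[i)] \textbf{Speed and semigroup.} The limit
\begin{equation}\label{eq:speed}
v=\lim_{n\to\infty}\frac{\E|LF_n|}{\E|NF_n|}
\end{equation}
exists and is finite. It is positive if and only if $L$ has an essential move. For all $G\in\cC$ and $T<\infty$,
\begin{equation}\label{eq:semigroup}
\lim_{n\to\infty}\ \sup_{t\le T}\big\|e^{t\tau_nL}G_n-e^{-vt\tau_nN}G_n\big\|=0 .
\end{equation}
If there are finitely many rules, the supremum is $O(n^{-\gamma})$ for some $\gamma>0$.

\item[ii)] \textbf{Scaling limit.} The process $(n^{-1}\omega(t\tau_n))_{t\ge0}$ converges in law to $(\omega^\infty(vt))_{t\ge0}$, both in finite dimensional distributions and in the Skorokhod space $D([0,\infty),\cS)$.
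\end{enumerate}
\end{theorem}

The following examples are checked in Section \ref{sec:examples}.

\begin{center}
\begin{tabular}{l|l}
\emph{Process} & \emph{Speed $v$}\\ \hline
Independent resampling & $1$\\[2pt]
Exclusion \eqref{eq:excl}, symmetric or not & $\sum_zK(z)\kappa(z)$, with $0<\kappa(z)=\kappa(-z)\le1$\\[2pt]
Flip a tile if some neighbour is closed & positive\\[2pt]
Flip a tile if all its neighbours are open & $0$
\end{tabular}
\end{center}

\subsection{Comments}

\paragraph{Consequences for exclusion.}
The theorem covers nearest neighbour kernels, heavy tailed kernels, and reducible kernels such as jumps along a single line. The drift is invisible in the limit, since a kernel and its symmetrization have the same speed. For every non-zero kernel, the covariance of $F_n$ at times $0$ and $t\tau_n$ converges to that of the independent dynamics at time $vt$. The latter tends to zero as $t\to\infty$ \cite{GPS10}. Statement \eqref{eq:semigroup} says more than convergence in law: the two dynamics give asymptotically the same prediction for a macroscopic event even when every tile is known at time zero.

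\paragraph{The role of duality.}
The operator $N$ has two meanings. It generates independent resampling, and in the basis of orthogonal duality functions it counts the dual particles. For symmetric exclusion the dual process conserves this number, so $L$ and $N$ commute. It follows that
\[
\|e^{tL}f-e^{-vtN}f\|\le t\,\|(L+vN)f\| .
\]
The right side involves only static percolation. For $f=G_n$ it compares the number of pivotal moves with the number of pivotal tiles, and we show that these are asymptotically proportional. For a general local dynamics, each dual transition changes the number of particles by a bounded amount. The resulting commutator is negligible on the time scale $\tau_n$.

\paragraph{Sources of the ideas.}
Duality for the exclusion process was already used in percolation in \cite{BGS,GV}, where one follows the positions of the dual particles. Here only their number is used. Splitting an asymmetric generator by degree is familiar from the work of Landim and Yau \cite{LY}. Proposition \ref{prop:ratio} is a form of the four-arm coupling of \cite{GPS13}, which goes back to Kesten \cite{Ke86}. We prove the version we need, using a weighted contraction in the manner of \cite{HM}. The second moment computation in Proposition \ref{prop:replace} is modelled on the construction of pivotal measures in \cite{GPS13}. Essential moves are analogues of the essential enhancements of \cite{AG}.

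\paragraph{Scope.}
We work only on the triangular lattice and only with translation invariant rates. The results concern the scaling limit, and we make no claim about exceptional times on the lattice itself.

\subsection{Paper organization}

Section \ref{sec:prelim} collects the known facts that we use. Section \ref{sec:one} treats the dual generator and the static estimates, and proves part i) of Theorem \ref{thm:main}. Part ii) is deduced from it in Section \ref{sec:two}.

\section{Preliminaries: Krawtchouk polynomials and percolation}\label{sec:prelim}

The letters $c,C,\gamma$ denote positive constants that may change from line to line. The first two may depend on the rules and observables under discussion, but never on a length scale. Radii are rounded to integers when necessary.

\subsection{Duality functions and ladder operators}

With at most one particle per site, the normalized Krawtchouk polynomials for $\mu$ are $1$ and $2\omega_x-1$. Their products
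\[
\chi_S(\omega)=\prod_{x\in S}(2\omega_x-1),\qquad S\subset\T\text{ finite},
\]
form an orthonormal basis of $L^2(\mu)$, and $N\chi_S=|S|\chi_S$. Exchanging two coordinates of $\omega$ has the same effect as exchanging the two sites in $S$. Hence $\chi_S(\omega)$ is a self-duality function for symmetric exclusion; this is the case $j=1/2$ in \cite{FG}.

The lowering and raising operators at $x$ are
\[
a_x\chi_S=\mathbf 1_{x\in S}\,\chi_{S\setminus\{x\}},\qquad
a_x^*\chi_S=\mathbf 1_{x\notin S}\,\chi_{S\cup\{x\}} .
\]
The operators $I,a_x,a_x^*,a_x^*a_x$ span all operators acting on the coordinate $x$. Write $a_B=\prod_{x\in B}a_x$. Then the products $a_A^*a_B$, with $A,B\subset D$, form a basis of the operators acting on the coordinates in $D$.

\subsection{Arms and interfaces}

Let $A(r,R)=B_R\setminus B_r$. Let $\alpha_j(r,R)$ be the probability that this annulus is crossed by $j$ disjoint arms of alternating colours, and let $\alpha_3^+(r,R)$ be the analogous probability in a horizontal or vertical half-plane. Put $\alpha_4(R)=\alpha_4(0,R)$ and $s(R)=R^2\alpha_4(R)$. We use the Russo--Seymour--Welsh (RSW) estimates and the following standard bounds \cite{Ke87,Nol,GS}. For $1\le r\le\rho\le R$,
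\begin{gather}
\alpha_4(r,R)\asymp\alpha_4(r,\rho)\,\alpha_4(\rho,R),\qquad
\alpha_4(R)\asymp\alpha_4(r)\,\alpha_4(r,R),\label{eq:qm}\\
\alpha_4(r,R)\ge c(r/R)^{2-\gamma},\qquad
\alpha_6(r,R)+\alpha_3^+(r,R)\le C(r/R)^2,\qquad
\alpha_1(r,R)\le C(r/R)^\gamma .\label{eq:arms}
\end{gather}
They imply
\begin{equation}\label{eq:s}
s(r)\le C(r/R)^\gamma s(R),\qquad \sum_{r\le R}r\,\alpha_4(r)\le Cs(R).
\end{equation}
The quantity $2\E|NF_n|$ is the expected number of pivotal tiles for $F_n$. It is also standard that
\begin{equation}\label{eq:piv}
\E|NF_n|\asymp s(n)\asymp1/\tau_n .
\end{equation}

An \emph{interface} of an annulus is a maximal curve made of edges that separate an open tile of the annulus from a closed one. A cluster or an interface of the annulus is \emph{crossing} if it joins the two boundaries. If there are $j\ge2$ open crossing clusters, then there are exactly $2j$ crossing interfaces. They cut the annulus into $2j$ \emph{sectors}. Each sector contains exactly one crossing cluster, which includes the tiles of the sector along its two interfaces. We give the sector the colour of that cluster, and these colours alternate. If $j\le1$, there are at most two crossing interfaces.

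We need the usual separation estimate.

\begin{lemma}\label{lem:sep}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. For all large $r$, the probability that two distinct crossing interfaces of $A(r,2r)$ have endpoints within distance $\delta r$ is at most $\varepsilon$.
\end{lemma}

\begin{proof}
An endpoint within $\delta^{1/4}r$ of one of the twelve corners forces an arm from that distance to distance $cr$. This has probability at most $C\delta^{\gamma/4}$. Cover the rest of the boundary by $C/\delta$ balls of radius $\delta r$. Two close endpoints near one of these balls force three alternating arms in a half-plane, from radius $C\delta r$ to radius $c\delta^{1/4}r$. By \eqref{eq:arms} and the rotation symmetry of $\T$, these events have total probability at most $C\delta^{-1}\delta^{3/2}$.
\end{proof}

\subsection{The continuum process}

Fix a metric on $\cS$. We use three facts.
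\begin{enumerate}
\item[(C1)] For the generator $-N$, the process $(n^{-1}\omega(t\tau_n))_{t\ge0}$ converges to $\omega^\infty$, in $D([0,\infty),\cS)$ and in finite dimensional distributions. The limit is a stationary reversible Markov process \cite{GPS18}.
\item[(C2)] The boundary in $\cS$ of the event that a given quad is crossed has probability zero under the law of $\omega^\infty(0)$ \cite[Section 5]{SSm}. Thus each $G\in\cC$ is almost surely continuous.
\item[(C3)] For each $\varepsilon>0$ there is a finite family of rectilinear quads such that any two points of $\cS$ crossing the same members of the family are within distance $\varepsilon$.
\end{enumerate}
Fact (C3) follows from compactness; compare \cite[Section 3]{GPS18}. If it failed, there would be two sequences with distinct limits that agree on larger and larger parts of a countable dense family of rectilinear quads. Take a quad crossed in one limit and not in the other. A slightly easier quad of the family is eventually crossed in one sequence and not in the other, which is a contradiction.

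By (C3), every continuous function on $\cS$ is a uniform limit of elements of $\cC$.

\section{Speed and semigroup: proof of Theorem \ref{thm:main} part i)}\label{sec:one}

\subsection{The generator on the dual side}

We first reduce \eqref{eq:semigroup} to a static estimate. Let $L^*$ be the adjoint of $L$ in $L^2(\mu)$.

\begin{proposition}\label{prop:dual}
Let $f$ be local. For each stationary rule $q$,
\begin{equation}\label{eq:rulebound}
\|L^qf\|\le C(|D|)\,(\max q)\,\|Nf\| .
\end{equation}
For each local dynamics, $f$ is in the domain of $L^*$ and
\begin{equation}\label{eq:Lbound}
\|Lf\|+\|L^*f\|\le C\|Nf\| .
\end{equation}
Moreover, for $v,t\ge0$ with $vt\le1$,
\begin{equation}\label{eq:duhamel}
\|e^{tL}f-e^{-vtN}f\|\le t\,\|(L+vN)f\|+Cvt^2\|Nf\| .
\end{equation}
\end{proposition}

\begin{proof}
Expand $L_0^q=\sum_{A,B\subset D}\ell(A,B)\,a_A^*a_B$. The coefficients are bounded by $C(|D|)\max q$. Since $L_0^q1=0$, those with $B=\emptyset$ vanish.

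Now sum over translations. In the part with $A=\emptyset$, the total coefficient of a given operator $a_{B'}$ is
\[
\sum_x\ell(\emptyset,B'-x)=\E[L^q\chi_{B'}]=0 ,
\]
by stationarity. Therefore, on local functions,
\begin{equation}\label{eq:normal}
L^q=\sum_{\emptyset\ne A,B\subset D}\ell(A,B)\,M_{A,B},\qquad
M_{A,B}=\sum_xa^*_{A+x}a_{B+x} .
\end{equation}

The operator $M_{A,B}$ maps degree $k$ to degree $k'=k+|A|-|B|$, and its matrix in the basis $(\chi_S)$ is non-negative. A set of $k$ sites contains at most $k$ translates of $B$, so the column sums are at most $k$. In the same way the row sums are at most $k'$, and $k'\le|D|k$ when $k\ge1$. By the Schur test, the norm on degree $k$ is at most $|D|^{1/2}k$. Different degrees have orthogonal images, so
\[
\|M_{A,B}f\|\le|D|^{1/2}\|Nf\| .
\]
This proves \eqref{eq:rulebound}. The formal adjoint of $M_{A,B}$ is $M_{B,A}$, and local functions are a core for $L$. Summing over the rules gives \eqref{eq:Lbound}.

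Next, $M_{A,B}\,e^{-uN}=e^{u(|A|-|B|)}e^{-uN}M_{A,B}$. With \eqref{eq:normal} this gives
\[
\|Le^{-uN}f-e^{-uN}Lf\|\le Cu\|Nf\|,\qquad 0\le u\le1 .
\]
The functions $e^{-uN}f$ stay in a finite dimensional space of local functions, so
\[
e^{tL}f-e^{-vtN}f=\int_0^te^{(t-u)L}(L+vN)\,e^{-vuN}f\,du .
\]
Both semigroups are contractions of $L^2(\mu)$, and \eqref{eq:duhamel} follows.
\end{proof}

\subsection{Switching rates at a four-arm point}

Suppose that a colouring $\xi$ of $A(r,R)$ has exactly two open crossing clusters. Its \emph{four-terminal function} $H:\{0,1\}^{B_r}\to\{0,1\}$ equals $1$ when these two clusters are joined by an open path in $B_R$. When $H=0$, the two closed crossing clusters are joined instead. The function $H$ is increasing. It records how the four crossing interfaces are paired when they are continued inwards. Let $\cH_r$ be the finite set of all such functions, as $R$ and $\xi$ vary.

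Fixing the colours in $A(r',r)$ gives a \emph{restriction} of $H$ to $B_{r'}$. The enlarged annulus $A(r',R)$ has at most two open crossing clusters. If it has two, the restriction is its four-terminal function. Otherwise the restriction is constant.

Fix a rule $q$ with $D\subset B_m$. For a Boolean function $H$ on $B_r$, with $r\ge m$, define
\[
\psi(H)=\PP(0\text{ is pivotal for }H),\qquad
\varphi^+(H)=\E\sum_\sigma q(\omega_D,\sigma)\,\mathbf 1\{H(\omega)=0,\ H(\omega^\sigma)=1\}.
\]
Define $\varphi^-$ by exchanging the values $0$ and $1$ of $H$. These three functionals vanish on constants. Each equals its own average over a $\mu$-random restriction to a smaller ball containing $B_m$. Also, $\psi(H)\le\alpha_4(r)$ for $H\in\cH_r$.

\begin{proposition}\label{prop:ratio}
There are constants $v_+,v_-\ge0$ such that
\begin{equation}\label{eq:ratio}
\big|\varphi^\pm(H)-\tfrac14v_\pm\,\psi(H)\big|\le Cr^{-\gamma}\alpha_4(r)
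\qquad\text{for all }r>m,\ H\in\cH_r .
\end{equation}
Moreover, $v_++v_->0$ if and only if $q$ has an essential move.
\end{proposition}

The proof rests on a minorization. Fix an even integer $\Lambda\ge2$ and $\delta>0$. Let $u$ be large and put $r=2\Lambda u$. For each $H\in\cH_{2r}$, fix a colouring $\xi$ of an annulus $A(2r,R)$ that defines it. Colour $A(u,2r)$ according to $\mu$, and introduce three objects.
\begin{itemize}
\item $\lambda_H$ is the law of the restriction of $H$ to $B_u$, with the mass on constant functions discarded.
\item $g(H)$ is the probability that $A(r,R)$ has four crossing interfaces whose inner endpoints are at mutual distance at least $\delta u$.
\item $\nu$ is the law of the four-terminal function $h$ of $A(u,r/2)$, restricted to the following event: this annulus has exactly four crossing interfaces, their outer endpoints are at mutual distance at least $\delta u$, and $h$ is not constant.
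\end{itemize}
Both $\lambda_H$ and $\nu$ are sub-probability measures on $\cH_u$, and $\nu$ does not depend on $H$.

\begin{lemma}\label{lem:minor}
There is $a=a(\Lambda,\delta)\in(0,1]$ such that $\lambda_H\ge a\,g(H)\,\nu$ for all large $u$ and all $H\in\cH_{2r}$.
\end{lemma}

\begin{proof}
We make two explorations. In the outer one, we continue the four crossing interfaces of $\xi$ inwards, until each has reached $B_r$ or returned to the boundary of $B_R$. We reveal only the tiles along them. In the inner one, we reveal the innermost ring of $A(u,r/2)$ and follow every interface of this annulus that starts on its inner boundary.

The explorations use disjoint regions, so they are independent. The first determines the event defining $g(H)$. The second determines the event defining $\nu$, and it also determines $h$. Indeed, the pairing of the four interfaces depends only on the colours in $B_{u+1}$ and on the explored interfaces. Condition on both explorations and suppose that both events occur. It suffices to show that the restriction of $H$ equals $h$ with conditional probability at least $a$.

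Number the sectors $\Sigma_1,\dots,\Sigma_4$ of $A(r,R)$ and $\Sigma'_1,\dots,\Sigma'_4$ of $A(u,r/2)$ counterclockwise, so that $\Sigma_i$ and $\Sigma_i'$ have the same colour. Let $p_i$ be the inner endpoint of the interface on the clockwise side of $\Sigma_i$. Let $p_i'$ be the outer endpoint of the interface on the clockwise side of $\Sigma_i'$.

Since the endpoints are separated, we can choose four disjoint corridors, of width at least $cu$ and length at most $Cu$, with the following shape. The $i$-th corridor has a middle part that crosses $A(r/2,r)$ from $\Sigma_i'$ to $\Sigma_i$, and a hook at each end. The outer hook lies in $A(r,2r)$, turns around $p_i$, and ends on the boundary of $B_r$ on the other side of $p_i$. The inner hook lies in $A(u,r/2)$ and turns around $p_i'$ in the same way. Here $c$ and $C$ depend only on $\Lambda$ and $\delta$.

Colour the unrevealed tiles using an independent sample $\omega'$ of $\mu$. By RSW, with probability at least $a$, for every $i$ the $i$-th corridor is crossed lengthwise in $\omega'$ by a path with the colour of $\Sigma_i$. Each hook starts and ends in different sectors, so this path meets revealed tiles in both hooks. Take a subpath that joins a revealed tile $z'$ of the inner hook to a revealed tile $z$ of the outer hook through unrevealed tiles only. It crosses no explored interface, so $z\in\Sigma_i$ and $z'\in\Sigma_i'$.

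The tile $z$ lies along a crossing interface, and therefore belongs to the crossing cluster of $\Sigma_i$. The tile $z'$ is joined to the innermost ring by revealed tiles of its own colour. If all unrevealed tiles had that colour, the inner exploration would be unchanged and $z'$ would lie in a crossing cluster inside $\Sigma_i'$. Hence $z'$ has the colour of $\Sigma_i'$. Our subpath then shows that $z'$ lies in the crossing cluster of $\Sigma_i'$ in the actual configuration too.

So the crossing clusters of $\Sigma_i$ and $\Sigma_i'$ are joined outside $B_u$, for each $i$. If $h=1$, the two open outer clusters are therefore joined. If $h=0$, the two closed ones are joined. Thus the restriction of $H$ is $h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ratio}]
\emph{Choice of constants.} Let $C_0\ge1$ satisfy $\alpha_4(r)\alpha_4(r,R)\le C_0\alpha_4(R)$ for all $r\le R$. By \eqref{eq:qm} and \eqref{eq:arms} we can choose $\Lambda$, and then $b\in(0,1/2]$, such that for all $u\ge1$
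\[
\alpha_4(u)\,\alpha_6(u,\Lambda u)\le\tfrac14\alpha_4(\Lambda u),\qquad
\alpha_4(4\Lambda u)\ge2b\,\alpha_4(u).
\]
Put $\varepsilon=b^2/(2C_0)$. Take $\delta\le1/2$ from Lemma \ref{lem:sep} and $a$ from Lemma \ref{lem:minor}. Let $u_k=(4\Lambda)^ku_0$, with $u_0>m$ large, and write $\pi_k=\alpha_4(u_k)$. Let $\nu_k$ be the measure $\nu$ for $u=u_k$.

For $H\in\cH_{u_{k+1}}$, a non-constant restriction to $B_{u_k}$ requires all four interfaces to reach that ball. By Lemma \ref{lem:sep}, the total mass of $\lambda_H$ therefore satisfies
\begin{equation}\label{eq:mass}
\lambda_H(1)\le\min\{1,\ g(H)+\varepsilon\}.
\end{equation}
If there are four alternating arms in $A(0,\Lambda u_k)$ and exactly four crossing interfaces in $A(u_k,\Lambda u_k)$, then the origin is pivotal for $h$. Removing the events of six arms and of close outer endpoints, we get
\begin{equation}\label{eq:nupsi}
\nu_k(\psi)\ge\alpha_4(\Lambda u_k)-\pi_k\,\alpha_6(u_k,\Lambda u_k)-\varepsilon\pi_k
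\ge\tfrac12\alpha_4(\Lambda u_k)\ge b\pi_k .
\end{equation}

\emph{Contraction.} Let $\varphi$ be $\varphi^+$ or $\varphi^-$, and set
\[
W(H,H')=\varphi(H)\psi(H')-\psi(H)\varphi(H'),\qquad \beta=(ab)^2,\qquad\theta=1-\beta/4 .
\]
We claim that
\begin{equation}\label{eq:contract}
|W(H,H')|\le C_1\theta^k\big[\psi(H)\psi(H')+\beta\pi_k^2\big]
\qquad\text{for }H,H'\in\cH_{u_k}.
\end{equation}
Choose $C_1$ so that this holds for $k=0$, and assume it for $k$. Let $H,H'\in\cH_{u_{k+1}}$, and write $g=g(H)$, $g'=g(H')$. By the averaging property and the antisymmetry of $W$,
\[
W(H,H')=\int W\,d\big(\lambda_H\otimes\lambda_{H'}-a^2gg'\,\nu_k\otimes\nu_k\big).
\]
The measure in parentheses is non-negative by Lemma \ref{lem:minor}. Its mass is at most $gg'+2\varepsilon$ by \eqref{eq:mass}. The induction hypothesis and \eqref{eq:nupsi} give
\begin{align*}
\frac{|W(H,H')|}{C_1\theta^k}
&\le\psi(H)\psi(H')-\beta gg'\pi_k^2+\beta(gg'+2\varepsilon)\pi_k^2\\
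&\le\psi(H)\psi(H')+\tfrac12\beta\pi_{k+1}^2
\ \le\ \theta\big[\psi(H)\psi(H')+\beta\pi_{k+1}^2\big].
\end{align*}
The second inequality uses $\pi_{k+1}\ge2b\pi_k$ and $\varepsilon\le b^2$. The third uses $\psi(H)\psi(H')\le\pi_{k+1}^2$ and $\theta\ge3/4$. This proves \eqref{eq:contract}.

\emph{Convergence.} By \eqref{eq:nupsi} there is $H_k^*\in\cH_{u_k}$ with $\psi(H_k^*)\ge b\pi_k$. Put $c_k=\varphi(H_k^*)/\psi(H_k^*)$. Taking $H'=H_k^*$ in \eqref{eq:contract} gives
\[
|\varphi(H)-c_k\psi(H)|\le C\theta^k\pi_k
\]
for $H\in\cH_{u_k}$. By averaging, the same bound holds for $H\in\cH_r$ with any $r\ge u_k$. For $H=H^*_{k+1}$ it yields $|c_{k+1}-c_k|\le C\theta^k$. Hence $c_k$ converges geometrically, and we call the limit $v_\pm/4$. Choosing $k$ with $u_k\le r<u_{k+1}$ proves \eqref{eq:ratio}. The finitely many smaller $r$ are absorbed in $C$.

\emph{Positivity.} Now let $\varphi=\varphi^++\varphi^-$. If there is no essential move, then $\varphi$ vanishes on every $\cH_r$, so $v_+=v_-=0$.

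Suppose that a move is essential, as witnessed in $B_R$. Consider the configurations before and after the move. In one of them, two open tiles of the outer ring are connected. In the other, they are separated by a closed path joining two closed tiles of that ring. Fix a large $k$ and colour the four quadrants of $A(u_k,\Lambda u_k)$ alternately. Join the four tiles to these quadrants by disjoint paths of their own colours in $A(R,u_k)$. The move then changes the four-terminal function of the quadrant colouring. Hence $\nu_k(\varphi)>0$.

For $j>k+1$, let $H^{(i)}$ be the random restriction of $H_j^*$ to $B_{u_i}$, and let $P_i$ be the probability that it is not constant. Then
\[
P_k\ge\frac{\psi(H_j^*)}{\pi_k}\ge\frac{b\pi_j}{\pi_k},\qquad
P_{k+1}\le\alpha_4(u_{k+1},u_j)\le\frac{C_0\pi_j}{2b\pi_k}.
\]
Set $g=0$ on constant functions. By \eqref{eq:mass},
\[
\E\,g(H^{(k+1)})\ge P_k-\varepsilon P_{k+1}\ge\frac{b\pi_j}{2\pi_k}.
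\]
Lemma \ref{lem:minor} now gives $\varphi(H_j^*)\ge a\,\nu_k(\varphi)\,\E\,g(H^{(k+1)})\ge c\pi_j$, with $c>0$ independent of $j$. Letting $j\to\infty$ in \eqref{eq:ratio} shows that $v_++v_->0$.
\end{proof}

\subsection{Replacing moves by single flips}

Keep the rule $q$ fixed. Let $\bar L_x$ be the generator that opens the tile $x$ at rate $v_+/2$ and closes it at rate $v_-/2$. For this rule the functionals $\varphi^\pm$ are exactly $v_\pm\psi/4$. Put
\[
X_x=L_x^q-\bar L_x .
\]
Say that a function \emph{sees only connections} in a ball if it depends on the tiles of the ball only through the colours of the outer ring and the open connections, inside the ball, between tiles of that ring. A crossing indicator has this property in every ball that avoids the boundary of its quad.

\begin{lemma}\label{lem:local}
If the bounded functions $f$ and $Y$ see only connections in $B(x,R)$, and $R$ is large, then
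\[
\big|\E[\,Y\,X_xf\mid\omega\text{ outside }B(x,R)\,]\big|
\le C\,\|f\|_\infty\|Y\|_\infty\,R^{-\gamma}\alpha_4(R).
\]
\end{lemma}

\begin{proof}
Take $x=0$ and $\|f\|_\infty=\|Y\|_\infty=1$, and put $r=\sqrt R$. Condition also on the colours in $A(r,R)$. Let $j$ be the number of open crossing clusters of this annulus.

If $j\le1$, then $f$ does not depend on $B_r$, so $X_0f=0$.

If $j=2$, let $H\in\cH_r$ be the four-terminal function. On $B_r$ both $f$ and $Y$ are functions of $H$, with values $f_0,f_1$ and $Y_0,Y_1$. The conditional expectation of $YX_0f$ equals
\[
(f_1-f_0)\Big[Y_0\big(\varphi^+(H)-\tfrac14v_+\psi(H)\big)-Y_1\big(\varphi^-(H)-\tfrac14v_-\psi(H)\big)\Big].
\]
By \eqref{eq:ratio}, this case contributes at most $Cr^{-\gamma}\alpha_4(r)\,\alpha_4(r,R)$.

Finally, $X_0f\ne0$ always requires four alternating arms in $A(m,R)$. So the case $j\ge3$ contributes at most $C\alpha_4(m,r)\,\alpha_6(r,R)$. The result follows from \eqref{eq:qm} and \eqref{eq:arms}.
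\end{proof}

\begin{proposition}\label{prop:replace}
For every $G\in\cC$,
\[
\|NG_n\|\le Cs(n),\qquad \Big\|\sum_xX_xG_n\Big\|\le Cn^{-\gamma}s(n).
\]
\end{proposition}

\begin{proof}
Let $Q_1,\dots,Q_k$ be the quads on which $G$ depends, dilated by $n$. By \emph{corners} we mean the vertices of these polygons and the endpoints of their four sides. Only tiles within bounded distance of the quads contribute to the sums. The boundedly many tiles near the corners contribute $O(1)$.

Partition the other relevant tiles according to their distance from the corners. This can be done with $O(1)$ sets $V$ of diameter at most $w$ for each dyadic $w\le n$, in such a way that, for $x\in V$, the ball $B(x,3w)$ contains no corner and meets at most one straight segment of each $\partial Q_i$. Fix one such set $V$.

\emph{One point.} Call a ball pivotal if making it all open or all closed gives different crossing values for some $Q_i$. For $x\in V$ and $1\le r<\rho\le3w$, let $\cA(x;r,\rho)$ be the event that the colouring of $B(x,\rho)\setminus B(x,r)$ can be completed to a configuration in which $B(x,r)$ is pivotal. We claim that
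\begin{equation}\label{eq:onepoint}
\PP(\cA(x;r,\rho))\le C\alpha_4(r,\rho).
\end{equation}
A ball that is pivotal for $Q_i$ is joined to the four sides of $Q_i$ by paths of alternating colours. At least three of these sides lie outside $B(x,\rho)$. Let $d$ be the distance from $x$ to $\partial Q_i$, truncated to the interval $[r,\rho]$. There are four alternating arms from radius $r$ to radius $d-O(1)$. There are also three alternating arms in a half-plane, around the nearest boundary point, from radius $Cd$ to radius $\rho/C$. Either range may be empty. By independence, \eqref{eq:qm} and \eqref{eq:arms}, the probability is at most $C\alpha_4(r,d)(d/\rho)^2\le C\alpha_4(r,\rho)$. This proves \eqref{eq:onepoint}.

\emph{Two points.} Let $x,y\in V$ be at distance $r$, with $r$ larger than a fixed constant. The bounded function $X_xG_n\,X_yG_n$ vanishes unless the three independent events
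\[
\cA(x;m,r/3),\qquad\cA(y;m,r/3),\qquad\cA(x;2r,3w)
\]
all occur. Here we assume, as we may, that $m\ge1$. Hence
\begin{equation}\label{eq:twopoint}
\E|X_xG_n\,X_yG_n|\le C\alpha_4(r)^2\alpha_4(r,w)\le C\alpha_4(r)\,\alpha_4(w).
\end{equation}
For bounded $r$, including $x=y$, the bound $C\alpha_4(w)$ follows directly from \eqref{eq:onepoint}. Summing over $x$ and $y$ and using \eqref{eq:s}, we obtain $\|\sum_{x\in V}X_xG_n\|\le Cs(w)$. The same argument applies to the terms of $N$. Summing over the sets $V$ with \eqref{eq:s} proves the first assertion.

\emph{Cancellation.} Let $w$ be large and $R=\sqrt w$. Suppose that $r\ge4R$ and that $B(x,R)$ meets no $\partial Q_i$. Then both $G_n$ and $X_yG_n$ see only connections in $B(x,R)$. The product $X_xG_n\,X_yG_n$ vanishes outside the event
\[
\cA(x;R,r/3)\cap\cA(y;m,r/3)\cap\cA(x;2r,3w),
\]
which is determined by the tiles outside $B(x,R)$. Lemma \ref{lem:local} and \eqref{eq:onepoint} therefore improve \eqref{eq:twopoint} to
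\[
\big|\E[X_xG_n\,X_yG_n]\big|\le CR^{-\gamma}\alpha_4(r)\,\alpha_4(w).
\]
For the remaining pairs we use \eqref{eq:twopoint}. There are at most $CRw$ tiles $x\in V$ for which $B(x,R)$ meets some $\partial Q_i$. Altogether,
\[
\Big\|\sum_{x\in V}X_xG_n\Big\|^2
\le Cs(w)^2\Big[R^{-\gamma}+\frac Rw+\frac{s(4R)}{s(w)}\Big]
\le Cw^{-2\gamma'}s(w)^2
\]
for some $\gamma'>0$. We may take $\gamma'$ smaller than the exponent in \eqref{eq:s}. Then the sum of $w^{-\gamma'}s(w)$ over dyadic $w\le n$ is at most $Cn^{-\gamma'}s(n)$. The triangle inequality gives the second assertion.
\end{proof}

\subsection{Conclusion and examples}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{thm:main}, part i)]
Let $q$ be a stationary rule. Since $\E[L^qF_n]=0$ and $F_n$ is increasing,
\[
\E\sum_xX_xF_n=-\tfrac12(v_+-v_-)\,\E|NF_n| .
\]
The left side is $o(s(n))$ by Proposition \ref{prop:replace}. So \eqref{eq:piv} forces $v_+=v_-$, and we call this value $v(q)$. Now $\sum_x\bar L_x=-v(q)N$, and Proposition \ref{prop:replace} reads
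\begin{equation}\label{eq:onerule}
\|(L^q+v(q)N)G_n\|\le Cn^{-\gamma}s(n),\qquad G\in\cC .
\end{equation}
In particular $v(q)=\lim_n\E|L^qF_n|/\E|NF_n|$. By \eqref{eq:rulebound}, \eqref{eq:piv} and Proposition \ref{prop:replace}, it follows that $v(q)\le C(|D|)\max q$.

For $L=\sum_jL^{q_j}$, put $v=\sum_jv(q_j)$. This sum is finite. By Proposition \ref{prop:ratio}, it is positive exactly when some rule has an essential move. Apply \eqref{eq:onerule} to the first $J$ rules and \eqref{eq:rulebound} to the others. This gives
\[
\limsup_{n\to\infty}\frac{\|(L+vN)G_n\|}{s(n)}\le C\sum_{j>J}\max q_j ,
\]
with $C$ independent of $J$. Hence $\|(L+vN)G_n\|=o(s(n))$. For $G_n=F_n$ this proves \eqref{eq:speed}.

Finally, apply \eqref{eq:duhamel} at time $t\tau_n$ and recall that $\tau_n\asymp1/s(n)$. For large $n$, the supremum in \eqref{eq:semigroup} is at most
\[
CT\,\frac{\|(L+vN)G_n\|}{s(n)}+\frac{CT^2}{s(n)} ,
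\]
which tends to zero. With finitely many rules it is $O(n^{-\gamma})$, by \eqref{eq:onerule} and \eqref{eq:s}.
\end{proof}

We now check the table. Let $q_z$ be the rule that moves a particle from $0$ to an empty site $z$ at rate one. It is stationary \cite[Chapter VIII]{Lig}. Put $\kappa(z)=v(q_z)$, so that \eqref{eq:excl} has speed $\sum_zK(z)\kappa(z)$.

Choose four of the six lattice half-lines from the origin that avoid $z$, and colour them alternately. Before the jump, the two open half-lines are joined through the origin. After it, the two closed ones are joined. The move is thus essential, and $\kappa(z)>0$.

Next, $\E|L^{q_z}F_n|=\frac14\sum_x\PP(E_{x,x+z})$. Here $E_{x,y}$ is the event that $F_n$ takes different values when $(\omega_x,\omega_y)$ is set to $(1,0)$ and to $(0,1)$. This sum is even in $z$. By monotonicity, on $E_{x,y}$ one of $x,y$ is pivotal. So $\E|L^{q_z}F_n|\le\E|NF_n|$ and $\kappa(z)\le1$.

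The two constrained flip dynamics are reversible for $\mu$, because the flip rate does not depend on the flipped tile. The same four half-lines show that the first has an essential move. The second has none, since a tile surrounded by open tiles affects no connection between other tiles.

\section{Scaling limit: proof of Theorem \ref{thm:main} part ii)}\label{sec:two}

Write $U^n_t=e^{t\tau_nL}$ and $V_t^n=e^{-t\tau_nN}$. Let $V_t$ be the semigroup of $\omega^\infty$, and let $\|\cdot\|_*$ be the $L^2$ norm under the law of $\omega^\infty(0)$.

\subsection{Finite dimensional distributions}

To iterate \eqref{eq:semigroup}, we need to know that $U_t^nG_n$ is again close to a function of finitely many crossings.

\begin{lemma}\label{lem:closure}
For $G,G'\in\cC$ and $t\ge0$, we have $\|U_t^nG_n-G_n'\|\to\|V_{vt}G-G'\|_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:semigroup} we may replace $U_t^n$ by $V^n_{vt}$. This operator is self-adjoint, so
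\[
\|V^n_{vt}G_n-G_n'\|^2=\langle G_n,V^n_{2vt}G_n\rangle-2\langle G_n',V^n_{vt}G_n\rangle+\|G_n'\|^2 .
\]
By (C1) and (C2), each term converges to the corresponding expectation for $\omega^\infty$. That process is Markov and reversible, so the limits add up to $\|V_{vt}G-G'\|_*^2$.
\end{proof}

\begin{proposition}\label{prop:fdd}
For $0\le t_1\le\dots\le t_k$ and $G^1,\dots,G^k\in\cC$,
\[
\E\prod_{i=1}^kG^i_n(\omega(t_i\tau_n))\longrightarrow\E\prod_{i=1}^kG^i(\omega^\infty(vt_i)).
\]
\end{proposition}

\begin{proof}
For $k=1$ this follows from stationarity, (C1) and (C2). Let $k\ge2$ and $t=t_k-t_{k-1}$, and assume that $|G^i|\le1$ for all $i$. By the Markov property, the last factor may be replaced by $U_t^nG_n^k$ on the left and by $V_{vt}G^k$ on the right, both evaluated at the previous time.

Given $\varepsilon>0$, use (C3) to choose $G'\in\cC$ with $\|V_{vt}G^k-G'\|_*<\varepsilon$. By Lemma \ref{lem:closure}, also $\|U_t^nG^k_n-G_n'\|<\varepsilon$ for large $n$. By stationarity, replacing the two functions by $G_n'$ and $G'$ changes each side by at most $\varepsilon$. Since $G^{k-1}G'\in\cC$, induction on $k$ completes the proof.
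\end{proof}

Continuous functions on $\cS$ are uniform limits of elements of $\cC$, and $\cS$ is compact. So the finite dimensional distributions converge.

\subsection{Tightness}

\begin{proposition}\label{prop:tight}
The processes $(n^{-1}\omega(t\tau_n))_{t\ge0}$ are tight in $D([0,\infty),\cS)$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$. Let $G^1,\dots,G^k$ be the crossing indicators of the family in (C3), and put $Z_n(t)=(G^i_n(\omega(t\tau_n)))_{i\le k}$. By \eqref{eq:Lbound} and Proposition \ref{prop:replace},
\[
\|U_h^nG_n^i-G_n^i\|+\|(U_h^n)^*G_n^i-G_n^i\|
\le h\tau_n\big(\|LG^i_n\|+\|L^*G^i_n\|\big)\le Ch .
\]
Given $\omega(t\tau_n)$, the past and the future are independent. The conditional probability that the $i$-th coordinate of $Z_n$ differs at times $t$ and $t+h$ is $|U_h^nG^i_n-G^i_n|$. For the times $t-h$ and $t$ it is $|(U_h^n)^*G^i_n-G^i_n|$. By the Cauchy--Schwarz inequality, uniformly in $n$ and in $t\ge h$,
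\[
\PP\big(Z_n(t-h)\ne Z_n(t),\ Z_n(t)\ne Z_n(t+h)\big)\le Ch^2,\qquad
\PP\big(Z_n(0)\ne Z_n(h)\big)\le Ch .
\]
These are the hypotheses of Chentsov's criterion \cite[Chapter 3, Theorems 8.6 and 8.8]{EK}. Hence $(Z_n)$ is tight in $D([0,\infty),\{0,1\}^k)$.

On any time interval where $Z_n$ is constant, the rescaled configuration varies by at most $\varepsilon$ in $\cS$. So for each $T$, its Skorokhod modulus on $[0,T]$ at mesh $h$ exceeds $\varepsilon$ with a probability that tends to zero with $h$, uniformly in $n$. Since $\varepsilon$ is arbitrary and $\cS$ is compact, this proves tightness.
\end{proof}

Propositions \ref{prop:fdd} and \ref{prop:tight} together prove part ii) of Theorem \ref{thm:main}.

\end{document}
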